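# Block Krylov iteration is optimal: the matrix–vector complexity of low-rank approximation up to universal constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constant factors, the number of matrix–vector products needed for $(1+\varepsilon)$-approximate rank-$k$ approximation. The result holds for every dimension $N$, rank $k$ and Schatten norm, and for all $\varepsilon$ below a universal constant. In the spectral norm the answer is $\min\{N,k\varepsilon^{-1/2}\log(eN/k)\}$. In the Frobenius norm it is $\min\{N,k\varepsilon^{-1/3}\log^{2/3}(1/\varepsilon)\}$. This answers both open questions of Bakshi and Narayanan. The lower bound also shows that the Lanczos method is optimal for the top eigenvector in every dimension.

## 1. Introduction

A randomized algorithm accesses $A\in\mathbb R^{n_1\times n_2}$ through adaptively chosen exact products $Av$ and $A^\top u$. Other computation is free. On every input, with probability at least $2/3$, it must output a rank-$k$ orthogonal projector $P$ with
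$$\|A(I-P)\|_p\le(1+\varepsilon)\,\mathrm{OPT},\qquad \mathrm{OPT}=\min_{\operatorname{rank}B\le k}\|A-B\|_p .$$
Here $\|\cdot\|_p$ is the Schatten norm. Let $Q$ be the least worst-case number of products. Put $N=\min\{n_1,n_2\}$ and $L=\log(eN/k)$.

**Theorem 1.** There is a universal $\varepsilon_0>0$ such that, for all $1\le k<N$, $1\le p\le\infty$ and $0<\varepsilon\le\varepsilon_0$,
$$Q=\Theta(\min\{N,k\Psi\}),\qquad 
\Psi=\begin{cases}\dfrac{p^{1/6}}{\varepsilon^{1/3}}\log^{2/3}\dfrac{e}{p\varepsilon}+\min\{p,\sqrt{pL}\},&p\varepsilon\le1,\\[2mm] \min\{p,\sqrt{pL},L/\sqrt\varepsilon\},&p\varepsilon>1.\end{cases}$$
The implied constants are universal. The upper bound is attained by reading the whole matrix, or by randomized block Krylov iteration with block size $20k$ and depth $O(\Psi)$.

**Theorem 2.** There are universal $c,C>0$ such that the following holds for $d\ge Ck$ and $\varepsilon\le c$. Given a positive semidefinite $A\in\mathbb R^{d\times d}$, finding a rank-$k$ projector with $\operatorname{tr}(PA)\ge(1-\varepsilon)\sum_{i\le k}\lambda_i(A)$ with probability $2/3$ requires $c\min\{d,k\varepsilon^{-1/2}\log(d/k)\}$ products.

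### Previous results

The table omits constants, and every entry is capped at $N$.

| Norm | Previous lower bound | Previous upper bound | Theorem 1 |
|---|---|---|---|
| $p=\infty$ | $k\varepsilon^{-1/2}$ [Z+]; $\varepsilon^{-1/2}\log N$ if $k=1$ and $N\ge\mathrm{poly}(1/\varepsilon)$ [BN] | $k\varepsilon^{-1/2}\log N$ [MM] | $k\varepsilon^{-1/2}L$ |
| fixed $p$ | $k\varepsilon^{-1/3}$ [Z+], after [BCW] for $k=1$ | $k\varepsilon^{-1/3}\log\frac N\varepsilon$ [BCW]; $\varepsilon^{-1/3}\log\frac1\varepsilon$ if $k=1$ [BN] | $k\varepsilon^{-1/3}\log^{2/3}\frac1\varepsilon$ |
| varying $p\ge2$ | $k\min\{p^{1/6}\varepsilon^{-1/3},\varepsilon^{-1/2}\}$ [Z+] | $k(p^{1/6}\varepsilon^{-1/3}+\sqrt p)\log\frac N\varepsilon$ [BCW] | $k\Psi$ |

Zhang et al. [Z+] determined the polynomial order of $Q$ and left the logarithms open. Bakshi and Narayanan [BN] asked for the joint dependence on $k,\log N,\varepsilon$ in the spectral norm. They also asked for the transition in $p$ between dimension-free and dimension-dependent complexity. Theorem 1 answers both questions.

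For eigenspaces, Simchowitz, El Alaoui and Recht [SER] proved the bound $k\varepsilon^{-1/2}\log d$ when $d\ge\mathrm{poly}(k,1/\varepsilon)$. Braverman, Hazan, Simchowitz and Woodworth [BHSW] proved the bound $\Omega(d)$ when $k=1$ and $\varepsilon\asymp d^{-2}$. Theorem 2 covers the whole range. For $k=1$ it matches the Lanczos bound of Kuczyński and Woźniakowski [KW].

### Ideas

For the Frobenius norm, the logarithm must be proved when the number of queries is proportional to the dimension of the hard matrix. The reduction to Krylov methods in [C+, BN] needs dimension quadratic in the number of queries, so it does not reach this regime.

We tilt a Wishart matrix with a $k$-dimensional kernel by two determinants. One opens a relative gap $\gamma$ above the kernel. The other places a large cluster of eigenvalues just beyond the gap. We assign each query a weight that measures how much it sees of the cluster. Loop equations show that $q$ adaptive queries have expected total weight $O(q\sqrt\gamma+1)$. Concentration on the orthogonal group shows that a query raises a log-determinant overlap potential by at most a constant times its weight.

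The adaptive Wishart decomposition comes from [BHSW], and its use with a $k$-dimensional kernel from [Z+]. The log-determinant potential and the column-by-column likelihood ratio argument follow ideas of [SER].

For the upper bound, recall that a single-vector Krylov method removes an outlying eigenvalue at the cost of one degree. This is exploited in [BN, MMM]. We prove a block analogue: with block size $b$, one degree pays for $b/2$ eigenvalues, with no assumption on their spacing.

## 2. Tools

The letters $c,C$ denote positive universal constants that may change between occurrences. The notation of Sections 3 and 5 is local to each.

For $B\succeq0$ and a subspace $V$, the Schur complement $B/V$ is defined by
$$y^\top(B/V)y=\min_{v\in V}(y+v)^\top B(y+v).$$
It is monotone in $B$ and vanishes on $V$. We also view it as an operator on $V^\perp$. We write $\det_+$ for the product of the nonzero eigenvalues and $\Pi_V$ for orthogonal projection. Let $\mathrm{Wis}(s,f)$ be the law of $XX^\top$ for a standard Gaussian $s\times f$ matrix $X$. Put $\Delta(x)=\prod_{i<j}(x_j-x_i)$ on the chamber $0<x_1<\dots<x_s$.

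**(T1) Adaptive Bartlett decomposition** [BHSW, Z+]. Query $W\sim\mathrm{Wis}(s,f)$ adaptively at orthonormal vectors $v_1,\dots,v_t$, where $t<\min\{s,f\}$. Let $V_j=\operatorname{span}(v_1,\dots,v_j)$. Then
$$W=\sum_{j\le t}g_jg_j^\top+W/V_t,$$
where $g_1,\dots,g_j$ carry the same information as the first $j$ replies. Given the past, $g_j=R_jv_j+\xi_j$, with $R_j\sim\chi_{f-j+1}$ and $\xi_j$ an independent standard Gaussian in $V_j^\perp$. Given the transcript, $W/V_t\sim\mathrm{Wis}(s-t,f-t)$. For one query this is the classical Bartlett decomposition, and the rest is induction.

**(T2) Gaussian matrices** [HMT, W, Mu]. For $W\sim\mathrm{Wis}(s,f)$, each of the following holds with probability at least $0.999$:

- $\|W\|\le(\sqrt s+\sqrt f+4)^2$;
- $\|W^{-1}\|\le Cf/(f-s)^2$, if $f>s$;
- the $j$th smallest eigenvalue is at most $Cj^2/s$, if $f=s$.

For $f\ge s$, the compression of $W^{-1}$ to a fixed $j$-dimensional subspace is the inverse of a $\mathrm{Wis}(j,j+f-s)$ matrix. For independent $W_i\sim\mathrm{Wis}(s,f_i)$ with $f_i\ge s$, the eigenvalues of $W_1W_2^{-1}$ have density proportional to $\Delta(x)\prod_i x_i^{(f_1-s-1)/2}(1+x_i)^{-(f_1+f_2)/2}$. If $G$ is standard Gaussian with $b$ columns, then $\mathbb E\|BG\|\le\sqrt b\,\|B\|+\|B\|_F$.

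**(T3) FKG inequality** [KR]. A density proportional to $\Delta(x)\prod_i\omega(x_i)$ on the chamber is log-supermodular. Hence reweighting it by a coordinatewise nonincreasing function makes it stochastically smaller.

**(T4) Brascamp–Lieb inequality** [BL]. For a density $e^{-\mathcal V}$ on a convex domain with $\nabla^2\mathcal V\succ0$, we have $\operatorname{Var}F\le\mathbb E\,\nabla F^\top(\nabla^2\mathcal V)^{-1}\nabla F$.

**(T5) Bakry–Émery criterion** [AGZ]. In the Hilbert–Schmidt metric, $SO(s)$ has Ricci curvature $(s-2)/4$. Suppose $\mathrm{Ric}+\nabla^2\mathcal V\succeq\kappa>0$. Then, under the density proportional to $e^{-\mathcal V}$, every centered 1-Lipschitz $F$ satisfies $\mathbb Ee^{\kappa F^2/4}\le2$.

**(T6) Hypercontractivity** [J]. A polynomial $F$ of degree $j$ in Gaussian variables satisfies $\mathbb EF^4\le9^j(\mathbb EF^2)^2$.

## 3. The hard distribution

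**Theorem 3.** There are universal $c_*\in(0,1/8)$ and $C_*$ with the following property. Suppose positive integers $k,n,d$ and $\gamma\in(0,1)$ satisfy
$$n\ge C_*k,\qquad k\log(n/k)\le d\sqrt\gamma\le n/2,\qquad C_*n\log(e/\gamma)\le d.\tag{1}$$
Put $g=c_*\gamma$. There is a random $d\times d$ matrix $\overline W\succeq0$ with a $k$-dimensional kernel such that
$$\mathbb E\operatorname{tr}(I+p\overline W)^{-1}\le3(n+d/\sqrt p)\qquad(1\le p\le1/\gamma).\tag{2}$$
Moreover, suppose an algorithm makes at most $c_*k\gamma^{-1/2}\log(n/k)$ queries to $\overline W$ and outputs a rank-$k$ projector $P$. Then, with probability at least $3/4$:

1. all positive eigenvalues of $\overline W$ lie in $[g,1]$;
2. the compression of $\overline W$ to $\ker P$ has at least $k/2$ eigenvalues in $[0,g/2]$.

### 3.1 The ensemble

Put $\tau=\gamma d$ and $r=d-k$. Let $\eta$ be the small constant of Lemma 7, and let $C_1,C_2\ge1$ be the constants of Lemmas 6(b) and 8. Set
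$$m=\lfloor\eta n/(74C_1C_2)\rfloor,\qquad \nu=4\lfloor\eta m/4\rfloor,\qquad\alpha=\nu+k-1.$$
The proofs that produce $C_1,C_2$ use only $k+\nu\le m\le n/100$, so this is not circular. We choose $c_*$ next and $C_*$ last.

By (1), we have $\tau\le n$ and $\tau d\le n^2/4$. The quantities $n/k$, $d/n$ and $\tau d$ are as large as we please. Also $m,\nu,\alpha\asymp n$. Throughout, $q\le d/4$.

Let $W$ have density proportional to
$$\det{}_+(W)^{\nu/2}\det(W+\tau I)^{-n/2}\tag{3}$$
with respect to $\mathrm{Wis}(d,r)$. Put $U=\ker W$ and $\overline W=W/(9d)$. The positive eigenvalues of $W$ have law $\mathcal L_r$, where $\mathcal L_s$ is the law on $s$ points with density proportional to
$$\Delta(\lambda)\prod_{i\le s}\lambda_i^{\alpha/2}(\lambda_i+\tau)^{-n/2}e^{-\lambda_i/2}.$$
Write $\mathbb E_s$ for expectation under $\mathcal L_s$. Define $\mathcal N(z)=\sum_i z/(\lambda_i+z)$ and $h_s=\mathbb E_s\sum_i\tau/\lambda_i$.

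**Lemma 4.**

(a) For $s\le d$ and $z\ge2\tau$, we have $\mathbb E_s\mathcal N(z)\le2n+\sqrt{dz}$.

(b) $h_r-h_{r-q}\le C(q\sqrt\gamma+1)$.

*Proof.* The density vanishes on the boundary of the chamber. Integration by parts gives
$$\mathbb E_s\Big[\sum_i\varphi'(\lambda_i)+\sum_{i<j}\frac{\varphi(\lambda_i)-\varphi(\lambda_j)}{\lambda_i-\lambda_j}+\frac12\sum_i\varphi(\lambda_i)\Big(\frac\alpha{\lambda_i}-\frac n{\lambda_i+\tau}-1\Big)\Big]=0.$$
Let $a_s=\mathbb E_s\mathcal N(\tau)$. Taking $\varphi=1$ gives
$$\alpha h_s=na_s+s\tau.\tag{4}$$
For $z>\tau$ put
$$b(z)=\frac{nz}{z-\tau}-\alpha-z,\qquad F_s(z)=\Big(1-\frac\tau z\Big)\Big(sz+\frac{b(z)^2}4\Big),\qquad\mathcal N_2(z)=\sum_i\frac{z^2}{(\lambda_i+z)^2}.$$
Taking $\varphi(\lambda)=\lambda/(\lambda+z)$ gives
$$na_s=F_s(z)-\Big(1-\frac\tau z\Big)\mathbb E_s\big[(\mathcal N(z)-b(z)/2)^2+\mathcal N_2(z)\big].\tag{5}$$
For $z\ge2\tau$ we have $b(z)\le2n$. Since $a_s\ge0$, equation (5) gives $(\mathbb E_s\mathcal N)^2\le dz+2n\,\mathbb E_s\mathcal N$. This proves (a).

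For (b), let $s=r-q\ge d/2$. In the coordinates $\log\lambda_i$, the function $-\log\Delta$ is convex. The Hessian of the negative log-density therefore dominates $\operatorname{diag}\big(n\tau\lambda_i/(2(\lambda_i+\tau)^2)\big)$. By (T4), for $z>\tau$,
$$\operatorname{Var}_s\mathcal N(z)\le\mathbb E_s\sum_i\frac{2z^2\lambda_i(\lambda_i+\tau)^2}{n\tau(\lambda_i+z)^4}\le\frac{2z}{n\tau}\mathbb E_s\mathcal N(z).$$
By continuity there is $z_*>\tau$ with $\mathbb E_s\mathcal N(z_*)=b(z_*)/2$. At this point, the expectation in (5) is at most
$$e_*=\Big(1+\frac{2z_*}{n\tau}\Big)\mathbb E_s\mathcal N(z_*).$$

Let $z_0=n\sqrt\gamma$. Then $z_0\ge2\tau$ and $n^2\tau/z_0=dz_0\ge n$. We claim that $z_*\le36z_0$.

Suppose $z_*\ge z_0$. Then $0\le b(z_*)\le2n$, so $e_*\le n+2z_*/\tau$. We also have $b(z_*)^2\ge(n-\alpha)^2-2nz_*$ and $0\le b(z_0)\le n-\alpha+2n\tau/z_0$. These bounds give
$$F_s(z_*)\ge\frac{(n-\alpha)^2}4+\frac{(s-n)z_*}2-dz_0,\qquad F_s(z_0)\le\frac{(n-\alpha)^2}4+\frac52dz_0.$$
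By (5), $F_s(z_*)-e_*\le na_s\le F_s(z_0)$. Hence $z_*\big((s-n)/2-2/\tau\big)\le\frac92dz_0$. The bracket is at least $d/8$, which proves the claim.

Now (a) and (1) give $e_*\le Cn$. Applying (5) at $z_*$ to both $r$ and $s$ gives
$$n(a_r-a_s)\le qz_*+e_*\le Cn(q\sqrt\gamma+1).$$
Finally use (4), together with $\tau\le n\sqrt\gamma$ and $\alpha\asymp n$. ∎

Part (a) with $z=9d/p$ proves (2).

### 3.2 The posterior

Fix the algorithm's seed. We may assume that it makes exactly $q$ orthonormal queries $v_1,\dots,v_q$. Let $V_t$ be the span of the first $t$ queries, and let $\mathcal F_t$ be the transcript at time $t$. We often drop the index $t$.

In the splitting $V\oplus V^\perp$, write
$$W=\begin{pmatrix}T&B^\top\\B&S+BT^{-1}B^\top\end{pmatrix},\qquad S=W/V.$$
By (T1), $T$ is almost surely invertible. The following matrices are $\mathcal F_t$-measurable:
$$M=(W+\tau)/V-S=\tau I+B\big(T^{-1}-(T+\tau)^{-1}\big)B^\top,$$
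$$K=I+BT^{-2}B^\top,\qquad J=\tau M^{-1/2}KM^{-1/2}-I.$$
They satisfy $\tau I\preceq M\preceq\tau K$, so $J\succeq0$.

Put $\widetilde S=\tau M^{-1/2}SM^{-1/2}$. Let $\mu^t_1<\dots<\mu^t_{r-t}$ be its positive eigenvalues, with randomly signed unit eigenvectors $o_i$. Let $Y$ be a uniformly random orthonormal basis of its kernel.

We track the quantity $\mathcal E_t=\sum_i\log(1+\tau/\mu_i^t)$ and the following quadratic form on $U$:
$$\Omega_t(u)=|u|^2-\tau^{-1}\min_{v\in V_t}(u+v)^\top(W+\tau)(u+v)=\big|\Pi_{(W+\tau)^{1/2}V_t}\,u\big|^2.\tag{6}$$
Every $u\in U$ equals $(-T^{-1}B^\top y,\,y)$ for some $y\in\ker S$. Put $\hat u=(M/\tau)^{1/2}y\in\ker\widetilde S$. Then $|u|^2=y^\top Ky$, and the minimum in (6) is $y^\top My$. Thus
$$|u|^2=\hat u^\top(I+J)\hat u,\qquad\Omega_t(u)=\hat u^\top J\hat u.\tag{7}$$

For the next query $v=v_{t+1}$, define
$$w=\frac{M^{1/2}v}{|M^{1/2}v|},\qquad x=Y^\top w,\qquad\beta=\frac{v^\top Mv}{v^\top(S+M)v}=\frac\tau{\tau+w^\top\widetilde Sw}.$$
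The number $\beta$ is the weight of the query.

**Lemma 5.**

(a) Given $\mathcal F_t$, the eigenvalues and eigenframe of $\widetilde S$ have density proportional to
$$\exp\Big(-\frac1{2\tau}\operatorname{tr}\big((M-\tau I)\widetilde S\big)\Big)\det(I+Y^\top JY)^{\nu/2}$$
with respect to $\mathcal L_{r-t}\otimes\mathrm{Haar}$.

(b) $\mu_i^t\le\mu_i^{t+1}$ for $i<r-t$.

(c) $\Omega_{t+1}(u)-\Omega_t(u)=\beta\langle w,\hat u\rangle^2$, and $\mathcal E_t-\mathcal E_{t+1}\ge\beta(1-|x|^2)\ge0$.

*Proof.* We have $\det(W+s)=\det(T+s)\det(S+sK+O(s^2))$ as $s\to0$. Taking the coefficient of $s^k$ gives the first identity below. The second is the Schur determinant formula.
$$\begin{aligned}\det{}_+W&=\det T\,\det(M/\tau)\,\det{}_+\widetilde S\,\det(I+Y^\top JY),\\ \det(W+\tau)&=\det(T+\tau)\det(M/\tau)\det(\widetilde S+\tau).\end{aligned}\tag{8}$$

(a) By (T1) and Bayes' rule, we may write $S=DD^\top$, where $D$ is a $(d-t)\times(r-t)$ Gaussian matrix reweighted by (3). Substitute $\widetilde D=\sqrt\tau M^{-1/2}D$ and use (8). Lebesgue measure on $\widetilde D$ induces a Haar frame and the eigenvalue weight $\Delta(\mu)\prod_i\mu_i^{(k-1)/2}$. This gives the stated density.

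(b) For $s>0$, the inverses of $(W+s)/V$ and $(W+\tau)/V$ are the compressions of $(W+s)^{-1}$ and $(W+\tau)^{-1}$ to $V^\perp$. So the generalized eigenvalues of the pair $\big((W+s)/V,(W+\tau)/V\big)$ are the min–max values of
$$y^\top(W+\tau)^{-1}y\,\big/\,y^\top(W+s)^{-1}y$$
on $V^\perp$. The $i$th smallest value cannot decrease when $V^\perp$ shrinks. As $s\downarrow0$, these values tend to $k$ zeros and the numbers $\mu_i/(\mu_i+\tau)$.

(c) Since $Sy=0$, minimizing also over the direction $v$ lowers the minimum in (6) by $(v^\top My)^2/v^\top(S+M)v$. This is the first claim.

By (7) and (8),
$$e^{\mathcal E_0-\mathcal E_t}=\det(I-\Omega_t)\,\frac{\det(T+\tau)}{\det T}.$$
One query multiplies the first factor by $1-\beta|x|^2$. It multiplies the second by $v^\top(S+M)v/v^\top Sv=1/(1-\beta)$. Finally, $\log\frac{1-\beta|x|^2}{1-\beta}\ge\beta(1-|x|^2)$. ∎

**Lemma 6.**

(a) $\mathbb E(\mathcal E_0-\mathcal E_q)\le C(q\sqrt\gamma+1)$.

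(b) With probability at least $0.99$, $\mu_m^t\le C_1\tau(m/n)^2$ for all $t\le q$.

*Proof.* Since $M\succeq\tau I$, the density in Lemma 5(a) is nonincreasing in each eigenvalue. This persists after integrating over the frame. By (T3), $\mu^q$ is stochastically smaller than $\mathcal L_{r-q}$.

(a) The function $\log(1+x)$ is 1-Lipschitz on $[0,\infty)$. Lemma 5(b) therefore gives
$$\mathcal E_0-\mathcal E_q\le\sum_i\tau/\mu_i^0-\sum_i\tau/\mu_i^q.$$
The right side has mean at most $h_r-h_{r-q}$. Apply Lemma 4(b).

(b) By Lemma 5(b) and the domination, it suffices to bound $\lambda_m$ under $\mathcal L_{r-q}$. Let $s=\lfloor n/4\rfloor$, and condition on all but the lowest $s$ points. Their density is $\Delta(\lambda)\prod_i\lambda_i^{\alpha/2}(\lambda_i+\tau)^{-n/2}$ times a nonincreasing function.

By (T2) and (T3), these points are dominated by the eigenvalues of $\tau W_1W_2^{-1}$. Here $W_1\sim\mathrm{Wis}(s,s+\alpha+1)$ and $W_2\sim\mathrm{Wis}(s,n-s-\alpha-1)$. The matrix $W_1$ is a square Wishart matrix plus a matrix of rank at most $m$. By (T2), with probability at least $0.99$ its $m$th smallest eigenvalue is at most $Cm^2/n$, and $W_2\succeq cnI$. ∎

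### 3.3 The kernel stays hidden in the cluster

Put $\delta=(k/m)\log(m/k)$.

**Lemma 7.** There is a universal $\eta\in(0,1/100)$ with the following property. Let $k\le\nu\le\eta m$ with $\nu$ even. Let $M,J,\Lambda\succeq0$ satisfy $\|M\|\|\Lambda\|\le\eta m$. Let $[Y,O]$ be an orthogonal matrix of order $k+m$, where $Y$ has $k$ columns, with Haar density proportional to
$$e^{-\operatorname{tr}(MO\Lambda O^\top)}\det(I+Y^\top JY)^{\nu/2}.$$
Fix $w$ with $|w|\le1$, and put $x=Y^\top w$. Then, with probability at least $1-k/m$,
$$xx^\top\preceq C(Y^\top JY+\delta I)\qquad\text{and}\qquad|x|^2\le1/2.$$

*Proof.* Let $\Gamma=I-(I+Y^\top JY)^{-1}$. Then $0\preceq\Gamma\preceq I$ and $\Gamma\preceq Y^\top JY$.

Fix a unit vector $a\in\mathbb R^k$ and condition on $Y(I-aa^\top)$. With $y=Ya$, the frame $[y,O]$ spans a fixed space of dimension $m+1$. Let $\pi$ be the law on such frames with density proportional to $e^{-\operatorname{tr}(MO\Lambda O^\top)}$. The Schur determinant formula shows that the conditional law is $\pi$ reweighted by $\phi^{\nu/2}$, where
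$$\phi=(1-a^\top\Gamma a)^{-1}=y^\top(I+J')y\ge1.$$
Here $J'\succeq0$ depends only on the conditioning.

The Hessian of $\operatorname{tr}(MO\Lambda O^\top)$ on $SO(m+1)$ has norm at most $4\|M\|\|\Lambda\|\le4\eta m$. Sign changes of $y$ and of an eigendirection of $\Lambda$ preserve $\pi$. So we may restrict to $SO(m+1)$, and $\langle w,y\rangle$ is centered there. By (T5) with $\kappa=m/8$,
$$\mathbb E_\pi e^{m\langle w,y\rangle^2/32}\le2.\tag{9}$$

*First claim.* Since $\mathbb E_\pi\phi^{\nu/2}\ge1$, inequality (9) gives $\mathbb E\big[e^{m\langle x,a\rangle^2/32}\phi^{-\nu/2}\big]\le2$. Take a $\sqrt{k/m}$-net of the unit sphere of $\mathbb R^k$ with at most $(m/k)^k$ points. By Markov's inequality, with probability at least $1-2(m/k)^{-2k}$, every net point satisfies
$$\langle x,a\rangle^2\le96\delta-16(\nu/m)\log(1-a^\top\Gamma a).$$
If $a^\top\Gamma a\le1/2$, this gives $|\langle x,a\rangle|\le C(\sqrt\delta+|\Gamma^{1/2}a|)$. Otherwise the same bound follows from $|x|\le1$. Both sides are Lipschitz in $a$ with universal constants. So the bound extends to the whole sphere with a larger $C$.

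*Second claim.* A plane rotation changes $M$ by a matrix of rank at most $4$ and norm at most $\|M\|$. Hence the density of $y$ under $\pi$ is at least $e^{-4\eta m}$ times the uniform density.

For uniform $y$ and a unit vector $u$,
$$\mathbb E\langle y,u\rangle^\nu=\prod_{0\le j<\nu/2}\frac{2j+1}{m+1+2j}\ge\Big(\frac\nu{6m}\Big)^{\nu/2}.$$
Taking $u$ to maximize $\phi$, we have $\phi\ge(\max\phi)\langle y,u\rangle^2$. So, for small $\eta$,
$$\phi^{\nu/2}/\mathbb E_\pi\phi^{\nu/2}\le e^{4\eta m}(6m/\nu)^{\nu/2}\le e^{m/1000}.$$
By (9), $\mathbb P[\langle x,a\rangle^2>1/8]\le2e^{-m/400}$. A $1/2$-net with at most $5^k$ points gives $\mathbb P[|x|^2>1/2]\le2\cdot5^ke^{-m/400}$. For small $\eta$, the two failure probabilities sum to at most $k/m$. ∎

To apply the lemma, let $\mathcal G_t$ be generated by $\mathcal F_t$, all the $\mu_i^t$, and the $o_i$ with $i>m$. Define the $\mathcal G_t$-measurable event
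$$E_t=\{\|M_t\|\le74C_2n,\ \ \mu_m^t\le C_1\tau(m/n)^2\}.$$
On $E_t$ we have $\mu_m^t\le\tau$ and $\|M_t\|\mu_m^t/\tau\le\eta m$. By Lemma 5(a), Lemma 7 then applies conditionally on $\mathcal G_t$. We take $\Lambda=\operatorname{diag}(\mu_1^t,\dots,\mu_m^t)/(2\tau)$ and compress $M,J,w$ to the span of $Y,o_1,\dots,o_m$.

### 3.4 Bounding $M_t$

**Lemma 8.** Let $t\le q$ be a stopping time. With probability at least $0.98$,
$$\|W\|\le9d,\qquad W|_{U^\perp}\succeq c\tau(\nu/n)^2I,\qquad\|M_t/\ker S_t\|\le C_2n.$$

*Proof.* *A latent variable.* Given $W$, draw $Z\in\mathbb R^{d\times n}$ with independent $N(0,\tau(W+\tau)^{-1})$ columns. Lemma 4(a) and (T2) give $\mathbb E\|Z\|\le3\sqrt n$. So $\|Z\|^2\le Cn$ with probability at least $0.999$. Condition on such a $Z$ and on $U$.

The normalizing constant of the law of $Z$ cancels the second factor in (3). Therefore, on $U^\perp$,
$$W=\tau\Sigma^{-1/2}W_0\Sigma^{-1/2},\qquad\Sigma=\tau I+\Pi_{U^\perp}ZZ^\top\Pi_{U^\perp},\qquad W_0\sim\mathrm{Wis}(r,d+\nu).$$
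Put $\Sigma'=\Sigma+(2n^2/d)I$. If $W'\sim\mathrm{Wis}(r,r+j)$ with $1\le j\le n$, then with probability at least $0.998$,
$$\Sigma'\preceq C(n/j)^2W'.\tag{10}$$
Indeed, by (T2), $\|W'^{-1}\|\le Cd/j^2$, and the compression of $W'^{-1}$ to the range of $\Pi_{U^\perp}Z$ has norm at most $Cn/j^2$. Combine these with $\tau d\le n^2$ and $\|Z\|^2\le Cn$.

The first two claims follow from $\|W\|\le\|W_0\|$ and from (10) with $j=\nu+k$.

*Reduction to $W_0$.* We have
$$M/\ker S=(W+\tau)/(V+U)-W/(V+U).$$
On $U^\perp$ this equals $\tau\Sigma^{-1/2}M'\Sigma^{-1/2}$, where
$$V'=\Sigma^{-1/2}\Pi_{U^\perp}V,\qquad M'=(W_0+\Sigma)/V'-W_0/V'.$$
Since $\Sigma\succeq\tau I$, it suffices to bound $\|M'\|$. The space $V'$ is spanned by orthonormal adaptive queries $v'_j$ to $W_0$. In the notation of (T1),
$$M'=\Big(\Sigma+\sum_{j\le t}g_jg_j^\top\Big)\Big/V'.$$

*A coupling.* Let $R\sim\chi_f$ and $R^*\sim\chi_{f+i}$, where $f\ge d/2$ and $0\le i\le n$. Put $s=n/\sqrt d$. For $x>0$, the ratio of the densities of $R^*-s$ and $R$ has logarithmic derivative
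$$\frac{ix-(f-1)s}{x(x+s)}-s\le0,$$
by the AM–GM inequality. The quantile coupling thus satisfies $0\le R^*-R\le s$.

Use this coupling, with $i=n-\nu-k$, to replace each $g_j=R_jv_j'+\xi_j$ by $g_j^*=R_j^*v_j'+\xi_j$. Let $W^*$ be $\sum_{j\le q}g_j^*g_j^{*\top}$ plus a fresh $\mathrm{Wis}(r-q,r+n-q)$ matrix on the complement of $V'_q$. The coupling is invertible, so the $v_j'$ are also adaptive queries to $W^*$. By (T1), $W^*\sim\mathrm{Wis}(r,r+n)$.

We have $g_jg_j^\top\preceq2g_j^*g_j^{*\top}+2s^2v_j'v_j'^\top$. So (10) with $j=n$ gives
$$\Sigma+\sum_{j\le t}g_jg_j^\top\preceq\Sigma'+2W^*\preceq CW^*.$$
Thus $M'\preceq CS^*$, where $S^*=W^*/V'$. For a top unit eigenvector $w$ of $M'$, this yields $\|M'\|\le C/(w^\top(S^*)^{-1}w)$. Given the transcript at the stopping time, $w$ is fixed and $1/(w^\top(S^*)^{-1}w)\sim\chi^2_{n+1}$. Markov's inequality finishes the proof. ∎

**Lemma 9.** With probability at least $0.99$, the following holds for all $t<q$. If $\|M_t\|\le d$ and $\|W\|\le9d$, then $\|M_{t+1}\|\le37\|M_t\|$.

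*Proof.* Condition on $\mathcal F_t$ with $\|M\|\le d$. Write $S=DD^\top$ as in Lemma 5, in a basis containing $v=v_{t+1}$. Condition also on every row of $D$ except $z=D^\top v$. This row has dimension between $d/2$ and $d$.

Up to a constant, $\det_+W$ equals $\det(D^\top K^{-1}D)$. By Cauchy–Binet, this is a nonnegative polynomial $F(z)$ of degree at most $2$. Up to a constant, $\det(W+\tau)$ equals the scalar Schur complement of $S+M$ in the direction $v$. That number lies in $[\tau,|z|^2+d]$. With standard Gaussian expectations on the right, we obtain
$$\mathbb P[|z|^2\le d/4]\le(3/\gamma)^{n/2}\,\frac{\mathbb E[F^{\nu/2};|z|^2\le d/4]}{\mathbb E[F^{\nu/2};|z|^2\le2d]}.$$
The events $|z|^2\le d/4$ and $|z|^2>2d$ have Gaussian probability at most $e^{-cd}$. By (T6), $(\mathbb EF^\nu)^{1/2}\le3^{\nu/2}\mathbb EF^{\nu/2}$. Cauchy–Schwarz and (1) therefore bound the right side by $e^{-cd/4}$. A union bound gives $v^\top Sv=|z|^2\ge d/4$ at all relevant times.

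Let $y\in V_{t+1}^\perp$ be a unit vector, and put $\theta=-v^\top Sy/v^\top Sv$. This $\theta$ minimizes $(y+\theta v)^\top S(y+\theta v)$. Hence
$$y^\top M_{t+1}y\le(y+\theta v)^\top M_t(y+\theta v).$$
Finally, $\theta^2\le y^\top Sy/v^\top Sv\le36$. ∎

### 3.5 Proof of Theorem 3

Chebyshev approximation gives a polynomial $f$ of degree $O(\gamma^{-1/2})$ with $|(\lambda+\tau)f(\lambda)-1|\le1/2$ on $[0,9d]$. After the algorithm outputs $P$, append $O(k/\sqrt\gamma)$ queries so that $V_q\supset f(W)\operatorname{range}P$. The total number of queries satisfies
$$q\sqrt\gamma\le c_*k\log(n/k)+Ck.$$
In particular, $q\le d/4$ by (1).

**Step 1: all the events $E_t$ hold.** Let $t_*$ be the first time that $\|M_t\|>2C_2n$, or $q$ if there is no such time. Apply Lemma 8 at $t_*$. Since $M_0=\tau I$, the events of Lemmas 6(b), 8 and 9 imply $E_{t_*}$.

Let $w$ be a top unit eigenvector of $M_{t_*}$. The event $\{t_*=t\}\cap E_t$ is $\mathcal G_t$-measurable. So Lemma 7 gives $|Y^\top w|^2\le1/2$ on $E_{t_*}$, except with total probability at most $k/m$. At time $t_*$ we then have
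$$C_2n\ge w^\top(M/\ker S)w=w^\top M^{1/2}(I-YY^\top)M^{1/2}w\ge\|M\|/2.$$
Thus the threshold is never crossed. With probability at least $0.95$, all the $E_t$ and the conclusions of Lemma 8 hold.

**Step 2: the potential grows slowly.** Let $\Phi_t=\log\det(I+\Omega_t/\delta)$. By Lemma 5(c),
$$0\le\Phi_{t+1}-\Phi_t\le\beta\max_{0\ne u\in U}\frac{\langle w,\hat u\rangle^2}{\Omega_t(u)+\delta|u|^2}.$$
By (7), the maximum is always at most $1/\delta$. It is at most $C$ when the conclusion of Lemma 7 holds. On $E_t$, that conclusion fails with conditional probability at most $k/m\le\delta$.

The quantity $\bar\beta=\tau/\big(\tau+\sum_{i>m}\mu_i^t\langle w,o_i\rangle^2\big)$ is $\mathcal G_t$-measurable. On $E_t$ we have $\bar\beta/2\le\beta\le\bar\beta$, because $\mu_m^t\le\tau$. Lemmas 5(c) and 7 therefore give, on $E_t$,
$$\mathbb E[\Phi_{t+1}-\Phi_t\mid\mathcal G_t]\le C\bar\beta,\qquad\mathbb E[\mathcal E_t-\mathcal E_{t+1}\mid\mathcal G_t]\ge\bar\beta/8.$$
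The sequence $\mathcal E_t$ is nonincreasing, so Lemma 6(a) gives
$$\mathbb E\sum_{t<q}1_{E_t}(\Phi_{t+1}-\Phi_t)\le C(q\sqrt\gamma+1).$$
Combine Step 1 with Markov's inequality. With probability at least $3/4$, the conclusions of Step 1 hold and
$$\Phi_q\le C(q\sqrt\gamma+1)\le\tfrac k4\log(1/\delta).$$
The last inequality holds for small $c_*$ and large $C_*$, since $\log(1/\delta)\ge\frac12\log(n/k)$. Consequently $\Omega_q(u)\le\sqrt\delta\,|u|^2$ on a subspace $U'\subset U$ of dimension at least $k/2$.

**Step 3: the output.** Put $R=(W+\tau)^{1/2}$, and let $\Pi$ project onto $R^{-1}\operatorname{range}P$. The operator $(W+\tau)f(W)$ maps this space into $RV_q$. It has spectrum in $[1/2,3/2]$ and acts as a scalar on $U$. By (6), $|\Pi u|^2\le9\Omega_q(u)$ for all $u\in U$.

For a unit vector $u\in U'$, put $y=u-\Pi u$ and $z=R^{-1}y$. Then $z\in\ker P$ and $|y|^2\ge1-9\sqrt\delta$. Moreover,
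$$z^\top(W+\tau)z=|y|^2,\qquad|z|^2\ge\langle z,u\rangle^2=|y|^4/\tau.$$
Hence $z^\top Wz\le18\sqrt\delta\,\tau|z|^2$. The map $u\mapsto z$ is linear and injective. So the compression of $W$ to $\ker P$ has at least $k/2$ eigenvalues that are at most $18\sqrt\delta\,\tau$.

For small $c_*$, Lemma 8 places the positive eigenvalues of $W$ in $[9c_*\tau,9d]$. For large $C_*$, we have $18\sqrt\delta\le9c_*/2$. Divide by $9d$. ∎

## 4. The lower bounds

**Padding.** A lower bound for $d\times d$ matrices with $d\le N$ extends to the full dimensions by adding zero rows and columns. Indeed, project the output subspace onto $\mathbb R^d$ and complete it to dimension $k$. The new complement in $\mathbb R^d$ lies inside the old complement, so the residual does not increase.

**The bound $Q\ge k$** [Z+]. Take $A\sim\mathrm{Wis}(N,k)$. Then $\mathrm{OPT}=0$, so the output must equal $\operatorname{range}A$. After $q<k$ queries, (T1) shows that $\operatorname{range}A\cap V_q^\perp=\operatorname{range}(A/V_q)$ is a uniformly random nontrivial proper subspace of $V_q^\perp$. The success probability is therefore zero.

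**A choice of parameters.** Suppose $d/k$ is large and $g_0>0$ is small. Take
$$\gamma=\max\Big\{\frac{g_0}{c_*},\Big(\frac kd\log\frac dk\Big)^2\Big\},\qquad n=\big\lceil\max\{2d\sqrt\gamma,\sqrt{kd}\}\big\rceil.$$
These satisfy (1), and $\log(n/k)\ge\frac12\log(d/k)$. Theorem 3 thus applies, with $g\ge g_0$, to algorithms making at most
$$c\min\{d,\;k\,g_0^{-1/2}\log(d/k)\}\tag{11}$$
queries. In the rest of this section, $A=I-\overline W$.

**Proof of Theorem 2.** On the event of Theorem 3, $A$ is positive semidefinite and its top $k$ eigenvalues equal $1$. By interlacing, the $j$th smallest eigenvalue of the compression of $\overline W$ to $\ker P$ is at most the $j$th positive eigenvalue of $\overline W$. For at least $k/2$ indices it is smaller by at least $g/2$. Comparing traces gives $\operatorname{tr}(P\overline W)\ge kg/4$. Take $g_0=5\varepsilon$ in (11). ∎

**Proof of the lower bound in Theorem 1.** We always have $\sigma_j(A(I-P))\ge\sigma_{k+j}(A)$. On the event of Theorem 3, for $j\le\lceil k/2\rceil$, the left side is at least $1-g/2$ and the right side is at most $1-g$. Since $(1-g/2)/(1-g)\ge e^{g/2}$, for finite $p$ we get
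$$\|A(I-P)\|_p^p-\mathrm{OPT}^p\ge\tfrac k2(1-g)^p(e^{pg/2}-1).\tag{12}$$

*First bound.* Since $\mathrm{OPT}^p\le d(1-g)^p$, the algorithm fails on this event if
$$g\ge g_0:=2\varepsilon+2\log(4d/k)/p.$$
This also holds for $p=\infty$, by comparing the largest singular values. Take $d=\min\{N,\lfloor ke^{cp}\rfloor\}$ with $c$ small. We claim that
$$Q\ge c\min\{N,\;kp,\;k\sqrt{pL},\;kL/\sqrt\varepsilon\}.\tag{13}$$
If $d/k$ is bounded, then $N/k$ or $p$ is bounded, and $Q\ge k$ suffices. Otherwise $g_0$ is small and (11) applies. If $d=N$, this gives (13) directly. If $d<N$, then $\log(d/k)\asymp p$ and (11) is at least $ckp$.

*Second bound.* Let $\xi=p\varepsilon\le1$, and put
$$\ell=\log(e/\xi),\qquad t_0=\xi^{-1/3}\ell^{2/3}.\tag{14}$$
The first term of $\Psi$ is $t_0\sqrt p$. It remains to prove $Q\ge ckt\sqrt p$, where $t=\min\{t_0,N/(k\sqrt p)\}$. For bounded $t$, this follows from (13).

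Let $B$ be a large constant, and suppose $t$ is large in terms of $B$. Take
$$d=\lfloor kt\sqrt p\rfloor,\qquad n=\lceil k\sqrt t\rceil,\qquad\gamma=\frac{B\log^2t}{pt^2}.$$
Then (1) holds, $p\gamma\le1$, and Theorem 3 allows $\Theta(kt\sqrt p)$ queries.

By (2), $\operatorname{tr}(I+p\overline W)^{-1}\le Ckt$ with probability at least $0.9$. On the event of Theorem 3, this trace bounds $\mathrm{OPT}^p$. Success would then make the left side of (12) at most $C\xi kt$. The right side is at least $cBk\,t^{-2}\log^2t$. Therefore
$$B\le C\xi t^3/\log^2t\le C\xi t_0^3/\log^2t_0\le C.$$
This is false for large $B$. So the algorithm fails with probability greater than $1/3$. ∎

## 5. The upper bound

Reading the matrix costs $N$ products, so assume $N\ge Ck\Psi$. It suffices to achieve error $1+C\varepsilon$, because rescaling $\varepsilon$ by a constant changes $\Psi$ by a constant factor.

**The algorithm.** Let $H=AA^\top$, with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$. Draw a Gaussian matrix $G$ with $b=20k$ columns, and form
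$$\mathcal K=\operatorname{span}(G,HG,\dots,H^hG).$$
Let $X$ hold the top $k$ orthonormal Ritz vectors of $H$ in $\mathcal K$, with Ritz values $\Theta=\operatorname{diag}(\theta_1,\dots,\theta_k)$. Output the projector $P$ onto $\operatorname{range}(A^\top X)$, completed to rank $k$ if necessary. This is the algorithm of [MM] with a larger block, and it costs $O(kh)$ products.

The algorithm is exact when $\lambda_{k+1}=0$, so assume $\lambda_{k+1}>0$. We work in an eigenbasis of $H$. The rows $g_i^\top$ of $G$ are then independent standard Gaussians.

Put $\rho_j=\sigma_j(A(I-P))^2$. Since $X^\top A(I-P)=0$,
$$\lambda_{k+j}\le\rho_j\le\lambda_j,\qquad\rho_1\le\max_{z\perp X,\ |z|=1}z^\top Hz.$$
As in [BCW], pinching gives
$$\sum_j\big(\rho_j^{p/2}-\lambda_{k+j}^{p/2}\big)\le\sum_{j\le k}\big(\lambda_j^{p/2}-\theta_j^{p/2}\big)\qquad(1\le p<\infty).\tag{15}$$
Indeed, the block diagonal matrix $XX^\top A+A(I-P)$ is the average of $A$ and $(2XX^\top-I)A(2P-I)$.

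For $0<\gamma\le1$, let $s=\lceil\sqrt{7/\gamma}\rceil$ and define
$$\chi_\gamma(x)=\frac{T_s(x)-1}{s^2(x-1)},$$
where $T_s$ is the Chebyshev polynomial. The bounds $|T_s|\le1$ and $|T_s'|\le s^2$ on $[0,1]$, together with the Taylor expansion at $1$, give
$$0\le\chi_\gamma(x)\le\min\Big\{1,\frac\gamma{1-x}\Big\}\ \text{ on }[0,1],\qquad\chi_\gamma(x)\ge1+\frac{x-1}\gamma\ \text{ on }[1,\infty).\tag{16}$$
Call a polynomial $\psi$ a *filter* if $|\psi|\le1$ on $[0,1]$ and $\psi\ge1$ on $[1,\infty)$.

### 5.1 Operator-norm estimates

In this subsection, $(U_1,\Lambda_1)$ are the eigenpairs of $H$ with eigenvalue at least $1+\gamma$, and $D=\Lambda_1-I$.

**Lemma 10.** Suppose $\lambda_{4k+1}\le1$. Let $\psi$ be a filter with $\sum_{i>4k}\psi(\lambda_i)^2\le kT$, where $T\ge1$. Let $j\ge1$ and $h\ge\deg\psi+j\deg\chi_\gamma$. With probability at least $0.99$, the space $\mathcal K$ contains the columns of a matrix $U_1+F$ such that $F$ is supported on rows $i>4k$ and
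$$\|(H-I)F\|,\ \|FD\|\le C\gamma2^{-j}\sqrt T.$$

*Proof.* Split $G$ into its first $4k$ rows $G_1$ and its remaining rows $G_2$. Let $\Lambda_2=\operatorname{diag}(\lambda_i)_{i>4k}$ and $\phi=\psi\chi_\gamma^j$. Let $E$ consist of the first $4k$ rows of $U_1$. Then
$$\phi(H)GG_1^+E\phi(\Lambda_1)^{-1}=U_1+F,\qquad F=\phi(\Lambda_2)G_2G_1^+E\phi(\Lambda_1)^{-1}.$$
By (T2), $\|\psi(\Lambda_2)G_2\|\|G_1^+\|\le C\sqrt T$ with probability at least $0.99$. Apply (16). ∎

**Lemma 11.** Suppose $\lambda_{k+1}\le1$. Suppose $\mathcal K$ contains the columns of $U_1+F$, where $\|(H-I)F\|\le\gamma$ and $\|FD\|\le\gamma$. Then $\rho_1\le1+50\gamma$.

*Proof.* Let $(X',\Theta')$ be the remaining Ritz pairs, so that $\Theta'\preceq I$. Put $B=(U_1+F)^\top X'$. The Ritz equations give
$$DB+B(I-\Theta')=-\big((H-I)F-FD\big)^\top X'=:R,\qquad\|R\|\le2\gamma.$$
Thus $B=\int_0^\infty e^{-sD}Re^{-s(I-\Theta')}ds$. Since $D\succeq\gamma I$,
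$$\|D^{1/2}B\|\le2\gamma\int_0^\infty s^{-1/2}e^{-s\gamma/2}ds\le6\sqrt\gamma.$$
A unit vector $z\perp X$ satisfies $(U_1+F)^\top z=BX'^\top z$. Hence $|D^{1/2}U_1^\top z|\le7\sqrt\gamma$, and $z^\top(H-I)z\le49\gamma+\gamma$. ∎

**Lemma 12.** Suppose $\lambda_{k+1}\ge(1+4\gamma)\lambda_{4k+1}$ with $\gamma\le1$. Let $h\ge C\gamma^{-1/2}\log\frac{eN}{k\gamma\varepsilon}$. With probability at least $0.99$, we have $\rho_j\le(1+C\varepsilon)\lambda_{k+j}$ for all $j$.

*Proof.* Scale so that $\lambda_{k+1}=1+4\gamma$. Lemma 10 with $\psi(x)=x$ and $T=N/k$ gives
$$\|HF\|\le\|F\|\le\|F\Lambda_1\|\le\eta:=\gamma\varepsilon/20.$$
Hence $\theta_k\ge\lambda_k/(1+\eta^2)\ge1+2\gamma$. Apply Lemma 11 to $H/\lambda_{k+1}$, with $\varepsilon$ in place of $\gamma$ and the corresponding columns of $F$. This gives $\rho_1\le(1+C\varepsilon)\theta_k$.

Write $X=(U_1+F)B+X_2$ with $B=U_1^\top X$. The columns of $X_2$ lie in $\mathcal K\cap U_1^\perp$. Let $\Pi_2$ project onto this space. The Ritz equations give
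$$X_2=\Pi_2HX_2\Theta^{-1}+\Pi_2(HFB\Theta^{-1}-FB).$$
So $\|X_2\|\le\frac{1+\gamma}{1+2\gamma}\|X_2\|+2\eta$, which yields $\|X_2\|\le6\eta/\gamma$. The residual
$$R=HX-X\Theta=(I-\Pi_{\mathcal K})\big((HF-F\Lambda_1)B+HX_2\big)$$
therefore has norm at most $\varepsilon$.

Let $y=A^\top Xa$ and $y'\in\ker P$. Then $Ay=X\Theta a+Ra$, and both $Ra$ and $Ay'$ are orthogonal to $X$. Thus $|\langle Ay,Ay'\rangle|\le\varepsilon|Ay||Ay'|$ and $|Ay|^2\ge\theta_k|y|^2$. It follows that
$$A^\top A\succeq(1-\varepsilon)\big(\theta_kP+(I-P)A^\top A(I-P)\big).$$
So $\lambda_{k+j}\ge(1-\varepsilon)\min\{\theta_k,\rho_j\}$. Combine this with the bound on $\rho_1$. ∎

**The case $p\varepsilon>1$.** Suppose first that $\Psi=L/\sqrt\varepsilon$. Then $\log(1/\varepsilon)\le CL$. Take $h=C\Psi$.

If $\lambda_{k+1}\ge(1+4\varepsilon)\lambda_{4k+1}$, apply Lemma 12. Otherwise, Lemmas 10 and 11 with $\psi(x)=x$ give $\rho_1\le(1+50\varepsilon)\lambda_{k+1}$. Then $\rho_j\le(1+C\varepsilon)\lambda_{k+j}$ for $j\le k$, while $\rho_j\le\lambda_j$ for $j>k$. Hence
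$$\|A(I-P)\|_p\le2^{1/p}(1+C\varepsilon)\mathrm{OPT}\le(1+C\varepsilon)\mathrm{OPT}.$$

If instead $\Psi=\min\{p,\sqrt{pL}\}$, use the case $p\varepsilon\le1$ below at accuracy $1/p$.

### 5.2 Deflation by a matrix polynomial

**Lemma 13.** Let $g_1,\dots,g_s\in\mathbb R^b$ with $b$ even, and let $x_1,\dots,x_s<-2$. Let $n\ge1$ and $\kappa=2n+4$. Write each real $x$ as $\zeta+\zeta^{-1}$ with $\zeta\in\mathbb C$ and $|\zeta|\le1$. There is a real $b\times b$ matrix polynomial $\mathsf P$ of degree at most $n$ such that:

1. $|\mathsf P(x_i)^\top g_i|\le\kappa|g_i|$ for every $i$;
2. $\|\mathsf P(x)\|\le\kappa|\zeta|^{-n}$ for every real $x$;
3. for $x>2$, at least $b/2$ singular values of $\mathsf P(x)$ are at least $\zeta^{2s/b-n}-\kappa$.

*Proof.* We use a Blaschke–Potapov product [P]. Let $\zeta_i\in(-1,0)$ correspond to $x_i$. Set $B_0=I$ and
$$B_i(\zeta)=B_{i-1}(\zeta)\Big(I-u_iu_i^\top+\frac{\zeta-\zeta_i}{1-\zeta_i\zeta}u_iu_i^\top\Big).$$
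Here $u_i$ is a unit vector whose span contains $B_{i-1}(\zeta_i)^\top g_i$. The function $B=B_s$ is analytic and contractive on the closed unit disc, and $g_i^\top B(\zeta_i)=0$ for every $i$.

For $0<\zeta<1$, each scalar factor is at least $\zeta$, so $\det B(\zeta)\ge\zeta^s$. All singular values are at most $1$. So at least $b/2$ of them are at least $\zeta^{2s/b}$.

Write $B=\sum_jC_j\zeta^j$, where $\|C_j\|\le1$. Put
$$\mathsf P(x)=\sum_{j=0}^nC_j(\zeta^{j-n}+\zeta^{n-j}).$$
This is a polynomial in $x$ of degree at most $n$. The analytic function $\sum_{j>n}C_j\zeta^{j-n}$ has norm at most $n+2$ on the unit circle, and hence in the disc. Therefore $\|\mathsf P(x)-\zeta^{-n}B(\zeta)\|\le2n+3$. All three claims follow. ∎

### 5.3 The case $\xi=p\varepsilon\le1$

Use $\ell$ and $t_0$ from (14). They satisfy $1\le\ell\le t_0\le1/\xi$ and $\ell^2\le Ct_0$. Take $h=C\Psi$. Since $N\ge k\Psi$, we have $\log(p/\varepsilon)\le CL$.

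If $p>L$ and $\lambda_{k+1}\ge(1+4L/p)\lambda_{4k+1}$, then Lemma 12 finishes the proof. Assume this is not the case.

Let $Z=\mathrm{OPT}^p=\sum_{i>k}\lambda_i^{p/2}$. Scale so that $\max\{\lambda_{k+1}^{p/2},\xi Z/k\}=1$, and put $t=Z/k\le1/\xi$. When $p>L$, our assumption gives $Z\ge ke^{-2L}$.

There is a filter $\psi$ of degree $O(\min\{p,\sqrt{pL}\})$ with
$$\sum_{i>k}\psi(\lambda_i)^2\le16Z.\tag{17}$$
For $p\le L$, take $\psi(x)=x^{\lceil p\rceil}$. For $p>L$, write $x^{\lceil p\rceil}=\sum_jc_jT_j(x)$. The $c_j$ are nonnegative, sum to $1$, and satisfy $\sum_{j>J}c_j\le2e^{-J^2/(2\lceil p\rceil)}$ [SV]. Choose $J=O(\sqrt{pL})$ so that this tail is at most $e^{-2L}$, and take
$$\psi(x)=x\sum_{j\le J}c_jT_j(x)\Big/\sum_{j\le J}c_j.$$
The left side of (17) is then at most $8Z+8Ne^{-4L}\le16Z$.

Apply Lemmas 10 and 11 with $\gamma=1/p$, $T=16/\xi$ and $j=O(\ell)$. With probability at least $0.99$,
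$$\rho_1^{p/2}\le e^{25}.\tag{18}$$
If $t=1/\xi$, then $\|A(I-P)\|_p^p\le Z+Ck=(1+C\xi)Z$, and we are done. So assume $\lambda_{k+1}=1$.

Let $\mathcal D=\sum_{j\le k}(\lambda_j-\theta_j)\ge0$. On the event (18),
$$\|A(I-P)\|_p^p-Z\le Cp\,\mathcal D.$$
For $p<2$, this follows from (15), because $\lambda_j\ge1$ for $j\le k$. For $p\ge2$, it follows from (15) at exponent $2$, from (18), and from the mean value theorem. By Markov's inequality, it remains to prove
$$\mathbb E\mathcal D\le C\varepsilon Z.\tag{19}$$
Put $\gamma=\frac12\varepsilon\max\{t,1\}$, so that $\gamma\le1/(2p)$.

**Lemma 14.** Let $j\le k$ and $\sigma\in\{1-\gamma,1\}$ satisfy $\lambda_j\ge\sigma+\gamma$. There is a random $f\in\mathcal K$ with $f_j=1$, with $f_i=0$ for all other $i\le4k$, and with
$$\mathbb E\sum_{i>4k,\ \lambda_i\le\sigma}(\lambda_j-\lambda_i)f_i^2\le C\varepsilon Z/k.$$

*Proof.* Define
$$u=\min\{t_0,\max\{t,1\}\},\qquad w=(u/t_0)^3=\xi u^3/\ell^2,$$
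$$y_i=16p(\sigma-\lambda_i),\qquad x_i=2-y_i/w.$$
Let $\mathcal B=\{i>4k:4w<y_i\le4\}$. For $i\in\mathcal B$, we have $\lambda_i^{p/2}\ge(1-\frac3{4p})^{p/2}\ge1/2$. Also, $\mathcal B$ is empty if $u=t_0$. Hence $|\mathcal B|\le2ku$.

Apply Lemma 13 to the pairs $(g_i,x_i)$ with $i\in\mathcal B$, using $n=\lceil(C_0+1)(u+\ell)\rceil$ for a large constant $C_0$.

*Growth at $\lambda_j$.* We have $x_j-2\ge8\ell^2/u^2$, so the corresponding $\zeta$ satisfies $1/\zeta\ge1+\ell/u$. Since $(1+\ell/u)^{u+\ell}\ge e^\ell$, we get
$$\zeta^{2|\mathcal B|/b-n}\ge(e/\xi)^{C_0}\ge2\kappa/\xi.$$
So $\mathsf P(x_j)$ has at least $b/2$ singular values that are at least $\kappa/\xi$.

*Decay elsewhere.* Let
$$\phi(\lambda)=\psi(\lambda)\,\chi_{1/(32p)}(\lambda/\sigma)^s,\qquad s=\lceil n\log_2(2/w)\rceil+1.$$
We have $s\le C(u+\ell)\log(2t_0/u)\le Ct_0$, so $n+\deg\phi\le h$. Thus, for every $a\in\mathbb R^b$, the vector with coordinates
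$$f_i(a)=\phi(\lambda_i)\,g_i^\top\mathsf P(x_i)a$$
lies in $\mathcal K$.

For $i>4k$ with $\lambda_i\le\sigma$, we claim that
$$|\phi(\lambda_i)\mathsf P(x_i)^\top g_i|\le\kappa\,|\psi(\lambda_i)|\,|g_i|/\max\{1,y_i\}.\tag{20}$$
By (16), each factor $\chi$ is at most $\min\{1,1/(2y_i)\}$. There are three cases.

- If $y_i\le4w$, use part 2 of Lemma 13 with $|\zeta|=1$.
- If $i\in\mathcal B$, use part 1.
- If $y_i>4$, use part 2, with $|\zeta|^{-1}\le y_i/w$ and $(y_i/w)^n(2y_i)^{-s}\le1/y_i$.

By (16), we also have $\phi(\lambda_j)\ge1+p(\lambda_j-\sigma)$. Hence $\lambda_j-\lambda_i\le\phi(\lambda_j)\max\{1,y_i\}/p$. Consider the quadratic form
$$\mathcal Q(a)=\sum_{i>4k,\ \lambda_i\le\sigma}(\lambda_j-\lambda_i)f_i(a)^2.$$
By (17) and (20), $\mathbb E\operatorname{tr}\mathcal Q\le16\kappa^2\phi(\lambda_j)bZ/p$.

*Choice of $a$.* Let $\mathcal A$ be the intersection of three subspaces:

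- the span of the top $b/2$ right singular vectors of $\mathsf P(x_j)$;
- the solutions of $f_i(a)=0$ for all $i\le4k$ with $i\ne j$;
- the orthogonal complement of the top $k$ eigenvectors of $\mathcal Q$.

Then $\dim\mathcal A\ge5k$, and $\mathcal Q(a)\le|a|^2\operatorname{tr}\mathcal Q/k$ on $\mathcal A$. The objects $\mathsf P,\mathcal Q,\mathcal A$ are independent of $g_j$.

Put $a_0=\phi(\lambda_j)\Pi_{\mathcal A}\mathsf P(x_j)^\top g_j$ and $a=a_0/|a_0|^2$. Then $f_j(a)=1$. Given the other rows, $a_0$ is Gaussian with covariance at least $(\phi(\lambda_j)\kappa/\xi)^2\Pi_{\mathcal A}$. Therefore
$$\mathbb E\mathcal Q(a)\le\frac{\mathbb E\operatorname{tr}\mathcal Q}k\cdot\frac{\xi^2}{\phi(\lambda_j)^2\kappa^2(5k-2)}\le\frac{C\xi^2Z}{pk}\le\frac{C\varepsilon Z}k.\qquad∎$$

**Proof of (19).** For each $j\le k$, apply Lemma 14 with $\sigma=1$ if $\lambda_j\ge1+\gamma$, and with $\sigma=1-\gamma$ otherwise. The resulting vectors are the columns of a matrix $\binom IF$. Let $\Pi$ project onto its range. Since $\operatorname{tr}\Pi=k$,
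$$\mathcal D\le\sum_{j\le k}\lambda_j-\operatorname{tr}(\Pi H)=\sum_{j\le k}(\lambda_j-1)(1-\Pi_{jj})+\sum_{i>4k}(1-\lambda_i)\Pi_{ii}.\tag{21}$$
Moreover, $1-\Pi_{jj}\le\sum_iF_{ij}^2$ and $\Pi_{ii}\le\sum_jF_{ij}^2$.

If $\lambda_{4k+1}\le1-\gamma$, then (21) is at most $\sum_{i,j}(\lambda_j-\lambda_i)F_{ij}^2$. Lemma 14 bounds all of these terms and gives (19).

Otherwise $t\ge3(1-\frac1{2p})^{p/2}\ge1$. The terms of (21) with $\lambda_j<1+\gamma$ or $\lambda_i>1-\gamma$ then total at most $2k\gamma=\varepsilon Z$. The remaining terms are bounded by the sums in Lemma 14. This proves (19) and completes the proof of Theorem 1. ∎

## References

[AGZ] G. Anderson, A. Guionnet, O. Zeitouni. *An Introduction to Random Matrices.* Cambridge, 2010. Sections 2.3 and 4.4.

[BCW] A. Bakshi, K. Clarkson, D. Woodruff. Low-rank approximation with $1/\epsilon^{1/3}$ matrix-vector products. STOC 2022.

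[BHSW] M. Braverman, E. Hazan, M. Simchowitz, B. Woodworth. The gradient complexity of linear regression. COLT 2020.

[BL] H. Brascamp, E. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22, 1976.

[BN] A. Bakshi, S. Narayanan. Krylov methods are (nearly) optimal for low-rank approximation. FOCS 2023.

[C+] S. Chewi, J. de Dios Pont, J. Li, C. Lu, S. Narayanan. Query lower bounds for log-concave sampling. arXiv:2304.02599.

[HMT] N. Halko, P.-G. Martinsson, J. Tropp. Finding structure with randomness. *SIAM Review* 53, 2011.

[J] S. Janson. *Gaussian Hilbert Spaces.* Cambridge, 1997. Chapter 5.

[KR] S. Karlin, Y. Rinott. Classes of orderings of measures and related correlation inequalities I. *J. Multivariate Anal.* 10, 1980.

[KW] J. Kuczyński, H. Woźniakowski. Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. *SIAM J. Matrix Anal. Appl.* 13, 1992.

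[MM] C. Musco, C. Musco. Randomized block Krylov methods for stronger and faster approximate singular value decomposition. NeurIPS 2015.

[MMM] R. Meyer, C. Musco, C. Musco. On the unreasonable effectiveness of single vector Krylov methods for low-rank approximation. SODA 2024.

[Mu] R. Muirhead. *Aspects of Multivariate Statistical Theory.* Wiley, 1982. Chapter 3.

[P] V. Potapov. The multiplicative structure of J-contractive matrix functions. *Amer. Math. Soc. Transl.* 15, 1960.

[SER] M. Simchowitz, A. El Alaoui, B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. STOC 2018.

[SV] S. Sachdeva, N. Vishnoi. Faster algorithms via approximation theory. *Found. Trends Theor. Comput. Sci.* 9, 2014.

[W] F. Wei. Upper bound for intermediate singular values of random matrices. *J. Math. Anal. Appl.* 445, 2017.

[Z+] H. Zhang, W. Wu, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li, Z. Lin. Matrix–vector complexity of low-rank approximation. arXiv:2609.35840, 2026.
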